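\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\G{{\mathcal G}}
\def\F{{\mathcal F}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\eps{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}
\title[Growth rates for the $\alpha$--Szeg\H{o} equation]{Exact growth rates for the cubic Szeg\H{o} equation with a linear perturbation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $i\partial_tu=\Pi(|u|^2u)+\alpha(u|1)$ on the Hardy space of the circle. For every $\alpha\in\R$, every $s>\frac12$ and every datum in $H^s$, rational or not, we compute the exponential growth rate of the $H^s$ norm. It is positive exactly when $\alpha>0$ and one of Xu's conservation laws $\ell_k$ vanishes. For $\alpha>0$ such data are dense and meagre, and generic smooth solutions exceed any prescribed subexponential rate. For $\alpha\le0$, which includes the cubic Szeg\H{o} equation, the $H^s$ norm is at most $C\exp(C|t|^{1/(2s+1)})$, and the exponent $1/(2s+1)$ is optimal.
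\end{abstract}
\maketitle

\section{Introduction}
This paper deals with the large time behavior of the $\alpha$--Szeg\H{o} equation
\begin{equation}\label{eq}
i\partial_tu=\Pi(|u|^2u)+\alpha(u|1),\qquad u(0)=u_0,\qquad\alpha\in\R,
\end{equation}
on the circle $\mathbb S^1$. Here $(f|g)=\int f\bar g\,\frac{d\theta}{2\pi}$, and $\Pi$ is the orthogonal projector onto the space $L^2_+$ of functions without negative frequencies. The case $\alpha=0$ is the cubic Szeg\H{o} equation of G\'erard and Grellier \cite{GG1,GG2,GG3}. The perturbation was introduced by Xu \cite{X1,X2}.

\subsection{Lax pair structure}
We write $\|\cdot\|$ for the $L^2$ norm, $H^s_+=H^s\cap L^2_+$, $C^\infty_+=\bigcap_sH^s_+$, and
\[
\|f\|_{H^s}^2=\sum_n(1+|n|)^{2s}|\hat f(n)|^2,\qquad\|f\|_W=\sum_n|\hat f(n)|.
\]
The backward shift, the Toeplitz operators and the shifted Hankel operator act on $L^2_+$ by
\[
S^*h=\Pi(\bar zh),\qquad T_fh=\Pi(fh),\qquad K_uh=\Pi(\bar zu\bar h).
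\]
The operator $K_u$ is antilinear. For $u\in H^{1/2}_+$, its square is nonnegative and of trace class.

\begin{theorem}[\cite{GG1,GG2,X1}]\label{lax}
For $s>\frac12$, equation \eqref{eq} defines a continuous global flow on $H^s_+$, smooth in time, which preserves the $L^2$ and $H^{1/2}$ norms. Moreover
\[
\frac{d}{dt}K_u=\Big[\frac i2K_u^2-iT_{|u|^2},K_u\Big].
\]
\end{theorem}

Let $\lambda_k=\sigma_k^2$, with $\sigma_1>\sigma_2>\dots>0$, be the distinct positive eigenvalues of $K_u^2$. Let $P_k$ be the orthogonal projector onto $\F_k=\ker(K_u^2-\lambda_k)$, and set
\[
u_k'=P_ku,\qquad v_k'=P_k1,\qquad\ell_k=\|u_k'\|^2-\alpha\|v_k'\|^2.
\]
The $\sigma_k$, their multiplicities and the $\ell_k$ are conserved \cite{X2}. In particular the manifolds $\mathcal L(N)=\{u:\operatorname{rk}K_u=N\}$, which consist of rational functions, are invariant.

\begin{theorem}[Xu \cite{X1,X2}]\label{xu}
Let $u_0\in\mathcal L(N)$. The trajectory is relatively compact in $\mathcal L(N)$ if $\alpha<0$, or if $\alpha>0$ and no $\ell_k$ vanishes. If $\alpha>0$, $K_{u_0}^2$ has only one positive eigenvalue, and $\ell_1=0$, then the $H^s$ norms grow exponentially for $s>\frac12$.
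\end{theorem}

The growing solutions in this theorem are solutions in $\mathcal L(1)$ composed with a Blaschke product. Chen \cite{Ch} recently used them to construct cascades for the half-wave equation. Xu \cite[Section 7]{X2} asks whether exponential growth is generic, and what happens in infinite rank. For related equations, exponentially growing solutions of low rank were described by Thirouin \cite{Th} and by Biasi and Evnin \cite{BE}.

For general data, the best upper bound that we know of is $Ce^{C|t|}$, for $s>1$ \cite{GG1,X1}. When $\alpha=0$, generic smooth solutions grow faster than any polynomial along a sequence of times \cite{GG3}, and the existence of exponentially growing solutions is recorded as an open problem in \cite[Section 2.2]{BE}.

\subsection{Main results}
\begin{definition}
An index $k$ is \emph{resonant} if $\alpha>0$ and $\ell_k=0$. A datum is resonant if it has a resonant index.
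\end{definition}

To a resonant datum we attach the conserved function
\[
D(\lambda)=1-\big((\lambda-K_u^2)^{-1}u\,\big|\,u\big)+\alpha\big((\lambda-K_u^2)^{-1}1\,\big|\,1\big),
\]
which is meromorphic on $\C\setminus\{0\}$ with residue $-\ell_k$ at $\lambda_k$, and the sets
\[
\G=\{x>0:\ xD(x)^2<4\alpha\},\qquad\Omega=(\C\setminus\R)\cup\G.
\]
Let $\gamma$ be the unique continuous function on $\C$ which is harmonic in $\Omega$, vanishes on $\R\setminus\G$, and is such that $\gamma(\lambda)-\frac12|\Im\lambda|$ is bounded (see Lemma~\ref{gaps}). We put
\[
\Gamma(u_0)=\max\{\gamma(\sigma_k^2):\ k\text{ resonant}\},
\]
and $\Gamma(u_0)=0$ if $u_0$ is not resonant.

\begin{theorem}\label{main}
Let $\alpha\in\R$, $s>\frac12$ and $u_0\in H^s_+\setminus\{0\}$. Then
\begin{equation}\label{rate}
\lim_{t\to\pm\infty}\frac{\log\|u(t)\|_{H^s}}{|t|}=(2s-1)\Gamma(u_0),
\end{equation}
and $\Gamma(u_0)>0$ if and only if $u_0$ is resonant. Furthermore:
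\begin{enumerate}
\item If $u_0$ is resonant and $K_{u_0}$ is of trace class, which is automatic when $s>1$ or $u_0$ is rational, then for some $C>0$ and all $t\in\R$,
\[
C^{-1}e^{(2s-1)\Gamma(u_0)|t|}\le\|u(t)\|_{H^s}\le Ce^{(2s-1)\Gamma(u_0)|t|}.
\]
\item If $u_0\in\mathcal L(N)$ is not resonant, its trajectory is relatively compact in $\mathcal L(N)$.
\end{enumerate}
\end{theorem}

The next two theorems describe how large a nonresonant solution can become.

\begin{theorem}\label{generic}
Let $\alpha>0$. Resonant rational functions are dense in $C^\infty_+$. Given a positive function $\varphi(t)=o(t)$, there is a dense $G_\delta$ subset of $C^\infty_+$, made of nonresonant data, on which
\[
\limsup_{t\to+\infty}\frac{\log\|u(t)\|_{H^s}}{\varphi(t)}=+\infty\qquad\text{for all }s>\tfrac12.
\]
\end{theorem}

\begin{theorem}\label{stretched}
Let $\alpha\le0$ and $s>\frac12$. Every solution with $u_0\in H^s_+$ satisfies
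\begin{equation}\label{up}
\|u(t)\|_{H^s}\le C\exp\big(C|t|^{\frac1{2s+1}}\big),\qquad t\in\R.
\end{equation}
Conversely, given a positive function $\varphi(t)=o\big(t^{\frac1{2s+1}}/\log t\big)$, there are data in $H^s_+$ with
\begin{equation}\label{low}
\limsup_{t\to+\infty}\frac{\log\|u(t)\|_{H^s}}{\varphi(t)}=+\infty.
\end{equation}
For $\alpha=0$, these data include a dense $G_\delta$ subset of $H^s_+$.
\end{theorem}

\begin{remark}\mbox{}\\
\noindent{\bf 1.} For $\alpha\ne0$, item (2) of Theorem~\ref{main} is contained in Theorem~\ref{xu}. Item (1) shows that Xu's necessary condition is always sufficient. Thus a rational solution either is bounded or grows exponentially in both time directions.

\noindent{\bf 2.} If all the $\ell_k$ vanish, then $D(\lambda)=1-(\|u_0\|^2-\alpha)/\lambda$, the set $\G$ is an interval, and $\gamma(x)=\frac12\sqrt{4\alpha x-(x+\alpha-\|u_0\|^2)^2}$ on $\G$. This covers the solutions of Theorem~\ref{xu}.

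\noindent{\bf 3.} By \eqref{up}, no $H^s$ solution of the cubic Szeg\H{o} equation grows exponentially. For smooth data, every Sobolev norm is $O(\exp|t|^\eps)$ for every $\eps>0$.
\end{remark}

\subsection{Organization of the paper}
Section 2 collects properties of $K_u$. Section 3 expresses the motion of its eigenfunctions through a $2\times2$ system driven by $(u|1)$. Section 4 estimates the eigenfunctions uniformly in time. Theorems~\ref{main}, \ref{generic} and \ref{stretched} are proved in Sections 5, 6 and 7. Section 8 states what is left open.

\section{Spectral analysis of the operator $K_u$}
Fix $u\in H^s_+$, $s>\frac12$. We write
\[
K=K_u,\quad A=K^2,\quad T=T_{|u|^2},\quad b=(u|1),\quad\Pi_-=I-\Pi,\quad Jh=\Pi_-(\bar uh)=\overline{zKh}.
\]
Let $\Sigma$ be the set consisting of $0$ and the $\lambda_k$, and let $R=R(\lambda)=(\lambda-A)^{-1}$ for $\lambda\notin\Sigma$. Splitting $\bar uh=\Pi(\bar uh)+Jh$, we find
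\begin{equation}\label{alg}
Ah=\Pi(uJh),\qquad Th=|u|^2h-uJh+Ah,\qquad T1=A1+\bar bu.
\end{equation}
The matrix of $A$ has entries $\sum_{l\ge1}\hat u(m+l)\overline{\hat u(n+l)}$, whence
\begin{equation}\label{comm}
AS^*h-S^*Ah=(h|u-b)S^*u-(h|1)S^*A1.
\end{equation}
From $Kh=\sum_n\overline{\hat h(n)}S^{*(n+1)}u$ we get, for $a\ge0$,
\begin{equation}\label{KW}
\|Kh\|_{H^a}\le\|u\|_{H^a}\|h\|_W,\qquad\|Kh\|_W\le\|u\|_W\|h\|_W.
\end{equation}

For a positive nondecreasing sequence $(\omega_n)$, let $\mathcal H_\omega\subset L^2_+$ be the Hilbert space with norm $\|h\|_\omega^2=\sum\omega_n|\hat h(n)|^2$. The Hilbert--Schmidt norm of $K$ on it satisfies
\begin{equation}\label{HS}
\|K\|_{HS(\mathcal H_\omega)}^2=\sum_{m,n}|\hat u(m+n+1)|^2\frac{\omega_m}{\omega_n}\le\sum_l\omega_l|\hat u(l)|^2\sum_{n<l}\frac1{\omega_n}.
\end{equation}
Suppose this is finite, as it is for $\mathcal H_\omega=H^s_+$. By the Fredholm alternative, $R(\lambda)$ and hence $P_k$ preserve $\mathcal H_\omega$. By density, $\F_k\subset\mathcal H_\omega$. So $A$ has the same nonzero eigenvalues, with the same algebraic multiplicities, on $\mathcal H_\omega$ and on $L^2_+$.

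For $\lambda\notin\Sigma$ we define
\begin{gather*}
y_1=Ru,\qquad y_2=R1,\qquad Y=\begin{pmatrix}y_1&y_2\\1+Jy_1&Jy_2\end{pmatrix},\\
F=(Ru|u),\qquad E=(R1|1),\qquad G=(Ru|1),\qquad G^*=(R1|u).
\end{gather*}
Note that $G^*(\lambda)=\overline{G(\bar\lambda)}$. The second identity below is a form of \cite[Lemma 3.1]{X2}.

\begin{lemma}\label{wr}
We have
\begin{equation}\label{det}
\det Y=-\frac1\lambda\ \text{ on }\mathbb S^1,\qquad(1-F)E+GG^*=\frac1\lambda.
\end{equation}
Moreover $h_1Jh_2=h_2Jh_1$ for all $h_1,h_2\in\F_k$.
\end{lemma}
\begin{proof}
Suppose that $h_j\in H^s_+$ and $(\lambda-A)h_j=c_j+d_ju$ with constants $c_j,d_j$, for $j=1,2$. Put $g_j=d_j+Jh_j$. On the one hand,
\begin{equation}\label{wr1}
h_1g_2-h_2g_1=h_1\big(d_2-\Pi(\bar uh_2)\big)-h_2\big(d_1-\Pi(\bar uh_1)\big)\in L^2_+.
\end{equation}
On the other hand, $\lambda h_j=ug_j+c_j-\Pi_-(uJh_j)$ by \eqref{alg}. So $\lambda(h_1g_2-h_2g_1)-(c_1d_2-c_2d_1)$ has only negative frequencies, and therefore vanishes. This gives the first and last assertions. The remaining one follows by evaluating \eqref{wr1} at $z=0$ with $h_j=y_j$.
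\end{proof}

The structure of $\F_k$ is known from \cite{AAK,GG3,GP}. We include a short proof of what we need, by Hitt's iteration for nearly invariant subspaces.

\begin{lemma}\label{eig}
The vectors $u_k',v_k'$ span a line $\C e_k$, with $\|e_k\|=1$. For each $h\in\F_k$ there is $\phi$ with $\|\phi\|_W<\infty$ such that $h=\phi e_k$ and $Jh=\phi Je_k$.
\end{lemma}
\begin{proof}
The absence of a double pole at $\lambda_k$ in \eqref{det} gives $|(u_k'|v_k')|=\|u_k'\|\|v_k'\|$. So the two vectors are linearly dependent. By \eqref{comm}, $S^*$ maps $\F_k\cap\{1,u\}^\perp$ into $\F_k$. If $u_k'=v_k'=0$, then $\F_k$ would be $S^*$-invariant and orthogonal to $1$, hence trivial. Thus $e_k$ exists.

The map $Bh=S^*(h-(h|e_k)e_k)$ sends $\F_k$ to itself, and
\[
h=(h|e_k)e_k+zBh,\qquad\|Bh\|^2=\|h\|^2-|(h|e_k)|^2.
\]
If $Bh=\zeta h$ with $|\zeta|=1$, then $h=\zeta zh$, so $h=0$. Hence $B$ has spectral radius less than $1$, and $h=\phi e_k$ with $\phi=\sum_n(B^nh|e_k)z^n$. Since $e_k\ne0$ almost everywhere, Lemma~\ref{wr} gives $Jh=\phi Je_k$.
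\end{proof}

\section{Conservation laws and transfer matrices}
From now on $u$ solves \eqref{eq} in $H^s_+$. Constants may depend on $\alpha,s,u_0$, but never on $t$. Let $U(t)$ be the unitary operator defined by $i\dot U=TU$, $U(0)=I$. Theorem~\ref{lax} gives $A(t)=U(t)A(0)U(t)^*$. Using \eqref{eq} and \eqref{alg}, we obtain
\begin{equation}\label{ydot}
i\dot y_1=Ty_1+\alpha by_2,\qquad i\dot y_2=Ty_2-\lambda y_2+1-\bar by_1.
\end{equation}
With $w=1-F-\alpha E$, it follows that
\begin{equation}\label{Gdot}
i\dot F=\alpha(bG^*-\bar bG),\qquad i\dot E=bG^*-\bar bG,\qquad i\dot G=\lambda G-bw.
\end{equation}
In particular $D=1-F+\alpha E$ and the $\ell_k$ are conserved. The residues of \eqref{ydot} give the system noticed in \cite{X2},
\[
i\partial_tu_k'=Tu_k'+\alpha bv_k',\qquad i\partial_tv_k'=(T-\lambda_k)v_k'-\bar bu_k'.
\]
So $U^*u_k'$ and $U^*v_k'$ solve a linear system with scalar coefficients, and we may take $e_k(t)=U(t)e_k(0)$. Set
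\[
\nu_k(t)=\max(\|u_k'(t)\|,\|v_k'(t)\|)>0.
\]
Then
\begin{equation}\label{nonres}
\inf_t\nu_k(t)>0\quad\text{if $k$ is not resonant.}
\end{equation}
This is clear if $\ell_k\ne0$. The only other nonresonant case is $\alpha=0$ and $u_k'\equiv0$, and then $\|v_k'\|$ is constant.

For $\lambda\in\C$, define matrices $V(t,\lambda)$ and $\Phi(t,\lambda)$, equal to $I$ at $t=0$, by
\[
i\dot V=\mathcal MV,\quad i\dot\Phi=\mathcal N\Phi,\qquad
\mathcal M=\begin{pmatrix}|u|^2+\lambda&-u\\\lambda\bar u&-|u|^2\end{pmatrix},\quad
\mathcal N=\begin{pmatrix}0&\bar b\\-\alpha b&\lambda\end{pmatrix}.
\]
The entries of $V$ are entire functions of $\lambda$ with values in the algebra $H^s(\mathbb S^1)$. Those of $\Phi$ do not depend on $z$.

\begin{proposition}
If $h_0\in\F_k(0)$ and $h(t)=U(t)h_0$, then
\begin{equation}\label{hV}
h(t)=V_{11}(t,\lambda_k)\,h_0+V_{12}(t,\lambda_k)\,J(0)h_0.
\end{equation}
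For $\lambda\notin\Sigma$,
\begin{equation}\label{factor}
V(t,\lambda)=Y(t,\lambda)\Phi(t,\lambda)Y(0,\lambda)^{-1}.
\end{equation}
\end{proposition}
\begin{proof}
Let $i\dot h=Th+f$. Theorem~\ref{lax} gives $\partial_t(Kh)=-i(T-A)Kh+iKf$, and \eqref{alg} gives $(T-A)Kh=|u|^2Kh-u\,\overline{zAh}$. Therefore
\[
i\dot h=|u|^2h-uJh+Ah+f,\qquad i\partial_t(Jh)=-|u|^2Jh+\bar uAh+Jf.
\]
If $f=0$ and $Ah=\lambda_kh$, this is the system with matrix $\mathcal M$ for $(h,Jh)$, which proves \eqref{hV}. Now apply these two equations to \eqref{ydot}, using $Ay_1=\lambda y_1-u$, $Ay_2=\lambda y_2-1$ and $J1=\bar u-\bar b$. The result is $i\dot Y=\mathcal MY-Y\mathcal N$, which proves \eqref{factor}.
\end{proof}

\begin{lemma}\label{Phi}
For $|\lambda|\le\delta\le1$ we have $\|\Phi(t,\lambda)\|\le C\delta^{-1/2}e^{C\sqrt\delta|t|}$, with $C$ independent of $\delta>0$. If $\alpha\le0$, then $\|\Phi(t,\lambda)\|\le C(1+|t|)e^{|t\Im\lambda|}$ for all $\lambda\in\C$.
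\end{lemma}
\begin{proof}
At $\lambda=-\delta$, consider the Hermitian matrix
\[
\mathcal Q=\begin{pmatrix}1-F&-\bar G\\-G&-E\end{pmatrix}.
\]
Its diagonal entries are positive and $O(1/\delta)$, and its determinant is $1/\delta$ by \eqref{det}. So its eigenvalues lie in $[c,C/\delta]$. By \eqref{Gdot}, $i\dot{\mathcal Q}=\mathcal N^*\mathcal Q-\mathcal Q\mathcal N$, so $\Phi^*\mathcal Q\Phi$ is constant. Hence $\|\Phi(t,-\delta)\Phi(t',-\delta)^{-1}\|\le C\delta^{-1/2}$ for all $t,t'$. As $\|\mathcal N(\lambda)-\mathcal N(-\delta)\|\le2\delta$, the first bound follows from Gronwall's lemma.

A column $(\phi_1,\phi_2)$ of $\Phi$ satisfies $\partial_t(|\phi_2|^2-\alpha|\phi_1|^2)=2\Im\lambda\,|\phi_2|^2$. This gives the second bound for $\alpha<0$. For $\alpha=0$ it bounds $\phi_2$, and we then integrate $i\dot\phi_1=\bar b\phi_2$.
\end{proof}

\section{Uniform estimates of the eigenfunctions}
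Put $X=X(t)=1+\|u(t)\|_{H^s}$ and $r=s-\frac12$. Let $\mu_1\ge\mu_2\ge\cdots$ be the $\sigma_k$ repeated with multiplicity. Choose orthonormal vectors $h_j(0)$ with $A(0)h_j(0)=\mu_j^2h_j(0)$, and let $h_j(t)=U(t)h_j(0)$. Then
\begin{equation}\label{norm}
\sum_j\mu_j^2\|h_j(t)\|_{H^r}^2=\sum_{m\ge0}(1+m)^{2r}\sum_{l>m}|\hat u(t,l)|^2\simeq\|u(t)-b(t)\|_{H^s}^2.
\end{equation}
We call a number $\eta$ \emph{admissible} if $\eta>0$, or if $\eta=0$ and $\sum_j\mu_j<\infty$. Constants may depend on $\eta$.

\subsection{The resolvent in the Wiener algebra}
\begin{proposition}\label{res}
Let $\eta$ be admissible, $0<\delta\le1$ and $\operatorname{dist}(\lambda,\Sigma)\ge\delta$. Then
\[
\|u\|_W\le CX^\eta,\qquad\|R(\lambda)f\|_W\le C_\delta X^\eta\quad\text{for }f\in\{1,\,u,\,S^*u,\,S^*A1\}.
\]
If $\eta>0$, one can take $C_\delta=\exp(C\delta^{-\frac1{2s}})$.
\end{proposition}
\begin{proof}
A trace class operator $B$ with singular values $s_j(B)$, such that $I-B$ is invertible, satisfies $\|(I-B)^{-1}\|\,|\det(I-B)|\le\prod_j(1+s_j(B))$; see \cite[Chapter V]{GK}. We apply this to $A/\lambda$ on $\mathcal H_\omega$. The determinant is $\prod_j(1-\mu_j^2/\lambda)$, and $|1-\mu_j^2/\lambda|^{-1}\le1+\mu_j^2/\delta$. Hence
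\begin{equation}\label{carl}
\|R(\lambda)\|_{\mathcal H_\omega\to\mathcal H_\omega}\le\frac1\delta\prod_j\Big(1+\frac{s_j(A;\mathcal H_\omega)}\delta\Big)\prod_j\Big(1+\frac{\mu_j^2}\delta\Big).
\end{equation}

\emph{The case $\eta=0$.} At each time, choose
\[
\omega_n=\frac{\sqrt{n+1}}{\|S^{*n}u\|+2^{-n}},\qquad\beta=\sum_n\frac1{\omega_n}.
\]
A dyadic decomposition and Bernstein's inequality give $\beta\le C(1+\|u\|_{B^{1/2}_{2,1}})\le C(1+\|u\|_{B^1_{1,1}})$. By Peller's theorem \cite[Chapter 6]{Pe}, used as in \cite{GG1,X1}, we have $\|u\|_{B^1_{1,1}}\le C(\|u\|+\sum_j\mu_j)$. So $\beta$ is bounded in time.

Since $\omega_n|\hat u(n)|^2\le2\sqrt{n+1}\,(\|S^{*n}u\|-\|S^{*(n+1)}u\|)$, summation by parts yields $\|u\|_\omega^2\le2\beta$. By \eqref{HS}, $\|K\|_{HS(\mathcal H_\omega)}^2\le2\beta^2$. Also $\omega_0\le1$, and $S^*$ is a contraction of $\mathcal H_\omega$. Thus $\|f\|_\omega$ and the right side of \eqref{carl} are bounded in time. We conclude with $\|h\|_W\le\sqrt\beta\|h\|_\omega$.

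\emph{The case $\eta>0$.} Let $0\le a<\frac12$. By \eqref{HS}, every Hankel operator satisfies
\begin{equation}\label{HSa}
\|K_v\|_{HS(H^a_+)}^2\le C_a\sum_ll|\hat v(l)|^2=C_a\|K_v\|_{HS(L^2_+)}^2.
\end{equation}
Truncating $u_0$ at degree $n$ gives a Hankel operator of rank at most $n$. Hence $\sum_{j>n}\mu_j^2\le Cn^{1-2s}$, and so $\mu_j\le Cj^{-s}$. In particular $\sum\mu_j<\infty$ if $s>1$.

By the Adamyan--Arov--Krein theorem \cite{AAK}, at each time there is a Hankel operator $K^{(n)}$ of rank at most $n$ with $\|K-K^{(n)}\|=\mu_{n+1}$. Then
\[
\|K-K^{(n)}\|_{HS(L^2_+)}^2\le2n\mu_{n+1}^2+\sum_{j>n}\mu_j^2\le Cn^{1-2s}.
\]
By \eqref{HSa}, the singular values of $K$ on $H^a_+$ are $O(j^{-s})$, and those of $A$ are $O(j^{-2s})$, uniformly in time. The four functions $f$ are bounded in $H^a$. So \eqref{carl} shows that $h=R(\lambda)f$ satisfies $\|h\|_{H^a}\le\exp(C\delta^{-\frac1{2s}})$.

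Next, $\lambda h=f+K^2h$ and \eqref{KW} give $\|h\|_{H^s}\le C\delta^{-1}X^2(1+\|h\|_W)$. Given $\vartheta\in(0,1)$, we have $\|h\|_W\le C\|h\|_{H^a}^{1-\vartheta}\|h\|_{H^s}^\vartheta$ if $a$ is close enough to $\frac12$. Therefore
\[
1+\|h\|_W\le\exp(C\delta^{-\frac1{2s}})X^{2\vartheta/(1-\vartheta)}.
\]
The same interpolation gives $\|u\|_W\le CX^\vartheta$. It remains to take $\vartheta$ small.
\end{proof}

\subsection{A group of eigenvalues}
\begin{proposition}\label{group}
There is $\theta\in(0,1)$, depending only on $s$, with the following property. Let $\mathcal D\subset\{|\lambda|\le\|A\|+1\}$ be open, with $\operatorname{dist}(\partial\mathcal D,\Sigma)\ge\delta$ and $0<\delta\le1$. Then
\[
\Big(\sum_{\mu_j^2\in\mathcal D}\mu_j^2\|h_j(t)\|_{H^r}^2\Big)^{1/2}\le\exp(C\delta^{-\frac1{2s}})\,X(t)^\theta\sup_{\lambda\in\partial\mathcal D}\|\Phi(t,\lambda)\|.
\]
\end{proposition}
\begin{proof}
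Fix $s'$ with $\max(\frac12,r)<s'<s$. Then $H^{s'}$ is an algebra of multipliers of $H^r$. By interpolation, $\|u\|_{H^{s'}}\le CX^{\theta_0}$ with $\theta_0=(s'-\frac12)/r<1$. Choose $\eta>0$ with $\theta=\theta_0+2\eta<1$. On $\partial\mathcal D$, \eqref{KW} and Proposition~\ref{res} give
\[
\|y_i\|_{H^{s'}}\le\delta^{-1}(1+\|u\|_{H^{s'}})(1+\|u\|_W\|y_i\|_W)\le\exp(C\delta^{-\frac1{2s}})X^\theta.
\]
Using this at $t=0$, with \eqref{det}, we also get $\|Y(0,\lambda)^{-1}\|_{H^{s'}}\le\exp(C\delta^{-\frac1{2s}})$.

By \eqref{factor}, the $H^{s'}$ norm of the first row of $V(t,\lambda)$ is bounded on $\partial\mathcal D$ by the right side of the claimed inequality. Since $V$ is entire, the same bound holds in $\mathcal D$. Finally, apply \eqref{hV}, the inequality $\|J(0)h\|_{H^r}\le C\|h\|_{H^r}$, and \eqref{norm} at $t=0$.
\end{proof}

\subsection{A single eigenvalue}
\begin{proposition}\label{single}
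Let $\eta$ be admissible and $\mu_j=\sigma_k$. Then
\[
\|h_j(t)\|_W\le C_j\frac{X^\eta}{\nu_k(t)},\qquad\sup_l|\hat h_j(t,l)|\le C_jX^\eta\nu_k(t).
\]
\end{proposition}
\begin{proof}
Integrate Proposition~\ref{res} over a small circle around $\lambda_k$. This bounds $\|u_k'\|_W$ and $\|v_k'\|_W$ by $CX^\eta$, so $\|e_k\|_W\le CX^\eta/\nu_k$. By Lemma~\ref{eig} at $t=0$ and \eqref{hV}, we have $h_j(t)=\phi e_k(t)$ with $\phi$ independent of $t$. The first estimate follows.

For $h\in\F_k(t)$, put $Bh=P_kS^*h$ and
\[
\Lambda h=h-zBh=(h|1)+z(I-P_k)S^*h.
\]
By \eqref{comm}, with an integral over the same circle,
\[
(I-P_k)S^*h=\frac1{2\pi i}\oint R(\lambda)\big[(h|1)S^*A1-(h|u-b)S^*u\big]\frac{d\lambda}{\lambda-\lambda_k}.
\]
Both scalar products are $O(\nu_k\|h\|)$, so $\|\Lambda h\|_W\le CX^\eta\nu_k\|h\|$. Iterating $h=\Lambda h+zBh$ gives
\[
\hat h(l)=\sum_{n=0}^l\widehat{\Lambda B^nh}(l-n).
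\]
Expand $B^nh$ in an orthonormal basis $(f_i)$ of $\F_k(t)$. As $B$ is a contraction, we obtain $|\hat h(l)|\le\|h\|\sum_i\|\Lambda f_i\|_W$. This is the second estimate.
\end{proof}

\section{Necessary and sufficient condition of norm explosion}
In the first two subsections, $u_0$ is resonant. The substitution $u(t)=\sqrt\alpha\,\tilde u(\alpha t)$ gives $A=\alpha\tilde A$, $D(\lambda)=\tilde D(\lambda/\alpha)$ and $\gamma(\lambda)=\alpha\tilde\gamma(\lambda/\alpha)$. We may therefore assume there that $\alpha=1$.

\subsection{The set $\G$}
By \eqref{det},
\[
\Delta:=D^2-\frac4\lambda=w^2-4GG^*.
\]
This function is independent of time, positive on $(-\infty,0)$, and tends to $1$ at infinity. Hence $\G=\{x>0:\Delta(x)<0\}$ is bounded. For $|\zeta|=1$, set
\[
f_\zeta=w-\zeta G-\bar\zeta G^*=1-\big(R(\zeta u+1)\,\big|\,\zeta u+1\big).
\]
Since $u$ is not constant, $\Im f_\zeta>0$ in the upper half-plane $\C_+$, and $f_\zeta'>0$ at every nonzero real point which is not a pole.

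\begin{lemma}\label{gaps}
If $k$ is resonant, then $\lambda_k\in\G$. The set $\R\setminus\G$ is a union of nondegenerate intervals. The function $\gamma$ exists, is unique, and is positive in $\Omega$. The maximum defining $\Gamma(u_0)$ is attained and positive.
\end{lemma}
\begin{proof}
Let $k$ be resonant. By Lemma~\ref{eig}, $\zeta u_k'+v_k'=0$ for some unimodular $\zeta$. Then $\Delta$ and $f_\zeta$ are regular at $\lambda_k$, while $f_{-\zeta}$ has residue $-4\nu_k^2$. On the real axis,
\[
\Delta=f_\zeta f_{-\zeta}-4\big(\Im(\zeta G)\big)^2\le f_\zeta f_{-\zeta}.
\]
Approaching $\lambda_k$ from both sides, we find $f_\zeta(\lambda_k)=0$, and then $\Delta(\lambda_k)\le-4\nu_k^2f_\zeta'(\lambda_k)<0$.

At a nonresonant eigenvalue, $\Delta\to+\infty$. On each component of $(0,\infty)\setminus\Sigma$, the functions $w-2|G|=\min_\zeta f_\zeta$ and $w+2|G|=\max_\zeta f_\zeta$ are nondecreasing, and $\Delta$ is their product. So $\G$ meets this component in an interval, possibly empty. This proves the second assertion. In particular $\Omega$ is regular for the Dirichlet problem.

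Choose $L$ with $\G\subset(0,L)$ and let $\gamma_0=\frac12\Re\sqrt{\lambda(L-\lambda)}$. We obtain $\gamma$ by subtracting from $\gamma_0$ the bounded harmonic function in $\Omega$ which agrees with $\gamma_0$ on $\R\setminus\G$. The maximum principle gives uniqueness, and hence $\gamma(\bar\lambda)=\gamma(\lambda)$. The function $\gamma-\frac12|\Im\lambda|$ is bounded and superharmonic in $\Omega$ and vanishes on $\R\setminus\G$, so it is nonnegative. Thus $\gamma>0$ in $\Omega$. Finally, $\gamma(0)=0$ and the $\lambda_k$ can accumulate only at $0$.
\end{proof}

\subsection{The decay of the resonant components}
The function $\gamma$ is the symmetric Martin function of $\Omega$ at infinity. Its role is suggested by the theory of Lyapunov exponents of reflectionless operators, see for instance \cite{PR,FLLZ}. We use no result from that theory.

\begin{proposition}\label{decay}
If $k$ is resonant, then $\log\nu_k(t)=-\gamma(\lambda_k)|t|+o(|t|)$ as $|t|\to\infty$. If $\sum_j\sigma_j<\infty$, the error is $O(1)$.
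\end{proposition}
\begin{proof}
\emph{Step 1: an auxiliary holomorphic function.} For $\lambda\in\C_+$, consider the polynomials
\[
G^*\xi^2-w\xi+G,\qquad G\xi^2-w\xi+G^*.
\]
They have no root on $|\xi|=1$, because no $f_\zeta$ vanishes, and they tend to $-\xi$ as $\lambda\to\infty$. So each has exactly one root in the unit disc, and this root is simple. Call these roots $m$ and $m^*$. They are holomorphic in $\C_+$. Both $w-2G^*m$ and $w-2Gm^*$ are square roots of $\Delta$ tending to $1$ at infinity, so they are the same branch $\sqrt\Delta$. Define
\[
\Xi=\lambda-\bar bm-bm^*=\lambda-\frac{2(\bar bG+bG^*)}{w+\sqrt\Delta}=\lambda-\frac{w-\sqrt\Delta}2\Big(\frac{\bar b}{G^*}+\frac bG\Big).
\]
We have $|\Xi-\lambda|\le2\|u_0\|$. Near a real point $x\notin\Sigma$ with $\Delta(x)>0$, the function $\Xi$ continues meromorphically and is real on the real axis. Being bounded in $\C_+$ near $x$, it has no pole there. Thus $\Im\Xi\to0$ at such points.

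On $\G$ we have $4|G|^2\ge-\Delta>0$. Any $\lambda_j\in\G$ is resonant, and there $G$ has a residue of modulus $\nu_j^2\ne0$. Hence $1/G$ and $w/G$ are holomorphic near $\G$, and $m,m^*,\Xi$ continue holomorphically across $\G$, locally uniformly in $t$. As $\sqrt\Delta$ is imaginary on $\G$, \eqref{Gdot} gives
\[
\Re\Xi=x-\Re\frac{bw}G=-\Im\frac{\partial_tG}G,\qquad\Im\Xi=\Im\sqrt\Delta\ \Re\frac bG\qquad\text{on }\G.
\]
Let $\kappa(t,x)=\Im(\partial_xG/G)$. It is real analytic in $x>0$, since real zeros and poles of $G$ contribute real terms to $\partial_xG/G$. We have shown that
\begin{equation}\label{Xi}
\partial_x\Re\Xi=-\partial_t\kappa\ \text{ on }\G,\qquad\Im\Xi(t,\lambda_k)=0.
\end{equation}

\emph{Step 2: a Green representation.} Fix $t$, define
\[
Z(\lambda)=\frac12\int_0^t\Im\Xi(t',\lambda)\,dt'-t\gamma(\lambda)\qquad\text{on }\C_+\cup\G,
\]
and extend it to $\Omega$ by $Z(\bar\lambda)=Z(\lambda)$. Then $|Z|\le C|t|$ and $Z(\lambda_k)=-t\gamma(\lambda_k)$. By \eqref{Xi} and the Cauchy--Riemann equations, the distributional Laplacian of $Z$ in $\Omega$ is the measure $(\kappa(0,x)-\kappa(t,x))\,dx$ on $\G$.

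Fix $\rho>0$ such that $[\lambda_k-2\rho,\lambda_k+2\rho]$ lies in $\G$ and contains no other point of $\Sigma$. For $0<\delta<\rho$, let $\G_\delta=\G\cap(\delta,\infty)$, and let $g_\delta$ be the Green function of the regular domain $\Omega_\delta=(\C\setminus\R)\cup\G_\delta$. Comparison with $\C\setminus(-\infty,0]$ and with a disc gives
\begin{equation}\label{green}
g_\delta(\lambda,x)\le\log\left|\frac{\sqrt\lambda+\sqrt x}{\sqrt\lambda-\sqrt x}\right|,\qquad g_\delta(\lambda_k,x)=\log^+\frac\rho{|x-\lambda_k|}+O(\sqrt x),
\end{equation}
uniformly in $\delta$ and $x\in\G_\delta$. The potential
\[
p_\delta(\lambda)=\frac1{2\pi}\int_{\G_\delta}g_\delta(\lambda,x)\big(\kappa(t,x)-\kappa(0,x)\big)\,dx
\]
has a bounded density. So it is bounded and tends to $0$ at every finite boundary point of $\Omega_\delta$.

The function $Z-p_\delta$ is bounded and harmonic in $\Omega_\delta$. By Step 1 and dominated convergence, it tends to $0$ at all but finitely many boundary points outside $[0,\delta]$. On $[0,\delta]$ its cluster values are $O(|t|)$. The harmonic measure of $[0,\delta]$ in $\C\setminus(-\infty,\delta]$, seen from $\lambda_k$, is $O(\sqrt\delta)$. The maximum principle with a finite exceptional set yields
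\begin{equation}\label{mp}
|t\gamma(\lambda_k)+p_\delta(\lambda_k)|\le C|t|\sqrt\delta.
\end{equation}

\emph{Step 3: the regular part of the potential.} We claim that, uniformly in $t$ and $\delta$,
\begin{equation}\label{var}
\int_{\G_\delta}\sqrt x\,|\kappa(t,x)|\,dx\le C\Big(1+\sum_{\lambda_j>\delta}\sigma_j\Big).
\end{equation}
On $\G$ we have $|m|=|m^*|=1$ and $m/m^*=G/\bar G$. So $2|\kappa|\le|\partial_xm|+|\partial_xm^*|$. If $m(x)=\zeta$ and $x\notin\Sigma$, then $f_{\bar\zeta}(x)=0$. This happens at most once in each component of $(0,\infty)\setminus\Sigma$. Therefore
\[
\sum_{x\in\G_\delta,\ m(x)=\zeta}\sqrt x\le\sqrt{\sup\G}+2\sum_{\lambda_j>\delta}\sigma_j.
\]
The integral of the left side over $|\zeta|=1$ is $\int_{\G_\delta}\sqrt x\,|\partial_xm|\,dx$. The same argument applies to $m^*$, and \eqref{var} follows.

\emph{Step 4: the singular part.} Let
\[
\mathcal I(t)=\frac1{2\pi}\int_{-\rho}^\rho\log\frac\rho{|\xi|}\ \kappa(t,\lambda_k+\xi)\,d\xi.
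\]
We claim that $|\mathcal I(t)|=-\log\nu+O(1)$, where $\nu=\nu_k(t)$. The function $q(\xi)=\xi G(t,\lambda_k+\xi)$ is holomorphic and bounded on $|\xi|\le2\rho$, uniformly in $t$. It satisfies $|q(0)|=\nu^2$, and $|q(\xi)|\ge c|\xi|$ for real $\xi$. Since also $|q(\xi)|\ge\nu^2-C|\xi|$, we get
\begin{equation}\label{q}
|q(\xi)|\ge c'(\nu^2+|\xi|),\qquad-\rho\le\xi\le\rho.
\end{equation}
As $\kappa=\Im(q'/q)$, the claim holds when $\nu$ is bounded below.

Suppose $\nu$ is small. Taking $\xi=\nu$ in \eqref{q} shows that $|q'(0)|\ge c'/2$. Hence $q(\xi)=q'(0)(\xi-\xi_0)+O(\xi^2)$ with $|\xi_0|\simeq\nu^2$. Taking $\xi=\Re\xi_0$ in \eqref{q} gives $|\Im\xi_0|\simeq\nu^2$. So $|\xi-\xi_0|\simeq\nu^2+|\xi|$ on $[-\rho,\rho]$, and
\[
\frac{q'(\xi)}{q(\xi)}=\frac1{\xi-\xi_0}+O(1),\qquad\kappa(t,\lambda_k+\xi)=\frac{\Im\xi_0}{|\xi-\xi_0|^2}+O(1).
\]
The main term is a Poisson kernel of mass $\pm\pi$ at scale $\nu^2$. Thus $2\pi|\mathcal I(t)|=\pi\log\nu^{-2}+O(1)$, as claimed.

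Combining this claim with \eqref{green}, \eqref{mp} and \eqref{var}, we obtain
\[
\big|\log\nu_k(t)+\gamma(\lambda_k)|t|\big|\le C\Big(1+|t|\sqrt\delta+\sum_{\lambda_j>\delta}\sigma_j\Big)
\]
for all $t$ and all $\delta\in(0,\rho)$. Both assertions follow.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Now $\alpha$ and $u_0\ne0$ are arbitrary. By conservation of mass, $X\simeq\|u\|_{H^s}$. Let $\eta$ be admissible with $2\eta(2s-1)<1$. If $\mu_j=\sigma_k$, then $h_j=\lambda_k^{-1}K^2h_j$. So interpolation, \eqref{KW} and Proposition~\ref{single} give
\[
\|h_j\|_{H^r}\le\|h_j\|_{H^s}^{1-\frac1{2s}}\le C_j\big(X^{1+2\eta}/\nu_k\big)^{1-\frac1{2s}}.
\]
Fix $\delta\in(0,1]\setminus\Sigma$. In \eqref{norm}, use this bound for the finitely many $j$ with $\mu_j^2>\delta$. For the others, use Proposition~\ref{group} with $\mathcal D=\{|\lambda|<\delta\}$, and Lemma~\ref{Phi}. We get
\[
X\le C_{\delta}\Big(1+X^\theta e^{C\sqrt\delta|t|}+\sum_{\lambda_k>\delta}\big(X^{1+2\eta}/\nu_k\big)^{1-\frac1{2s}}\Big).
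\]
Every power of $X$ on the right is less than one. Therefore
\begin{equation}\label{upper}
X(t)\le C_{\delta}\Big(e^{C'\sqrt\delta|t|}+\sum_{\lambda_k>\delta}\nu_k(t)^{-\frac{2s-1}{1-2\eta(2s-1)}}\Big),
\end{equation}
where $C'$ depends neither on $\delta$ nor on $\eta$.

In the other direction, a unit vector of $L^2_+$ with Fourier coefficients bounded by $\eps$ has at least half of its mass at frequencies $1+l\ge1/(2\eps^2)$. So \eqref{norm} and Proposition~\ref{single} give $X\ge c_k(X^\eta\nu_k)^{-(2s-1)}$, that is,
\begin{equation}\label{lower}
X(t)\ge c_k\,\nu_k(t)^{-\frac{2s-1}{1+\eta(2s-1)}}\qquad\text{for every }k.
\end{equation}

Insert \eqref{nonres} and Proposition~\ref{decay} in \eqref{upper} and \eqref{lower}. Letting $|t|\to\infty$ and then $\delta,\eta\to0$ gives \eqref{rate}. Lemma~\ref{gaps} shows that $\Gamma(u_0)>0$ for resonant data. For item (1), take $\eta=0$ and $C'\sqrt\delta\le(2s-1)\Gamma(u_0)$.

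For item (2), take $\delta$ smaller than every $\lambda_k$. The exponential term is then absent, so the trajectory is bounded in every $H^s$, hence relatively compact in $C^\infty_+$. Its limit points have the same singular values $\mu_j$ and therefore lie in $\mathcal L(N)$.\qed

\section{Generic large time behavior for the case $\alpha>0$}
\begin{proof}[Proof of Theorem~\ref{generic}]
Let $v$ be a polynomial of degree less than $n$. For $0<\eps<1$, set
\[
\Psi=\frac{z^n+\eps}{1+\eps z^n},\qquad u^\eps=\frac v{1+\eps z^n}+\eps\sqrt\alpha\,\Psi+\eps z\Psi^2.
\]
Then $u^\eps\to v$ in $C^\infty_+$ as $\eps\to0$. On the circle,
\[
u^\eps\overline\Psi=\frac v{z^n+\eps}+\eps\sqrt\alpha+\eps z\Psi,
\]
and the first term has only negative frequencies. Hence $K_{u^\eps}\Psi=\eps\Psi$, so $\eps=\sigma_k$ for some $k$. Also $(u^\eps|\Psi)=\sqrt\alpha\,(1|\Psi)\ne0$. By Lemma~\ref{eig}, $u_k'=\sqrt\alpha\,v_k'$. Thus $u^\eps$ is resonant, which proves the first assertion.

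Let $O_j$ be the open set of $u\in C^\infty_+$ for which $\mu_j$ is positive and simple and the corresponding $\ell_k$ is nonzero. We show that it is dense. For $n\ge\max(j,2)$, consider on polynomials $u$ of degree at most $n$ the function
\[
\mathcal P(u)=\det(L_{i+i'+1})_{0\le i,i'<n},\qquad L_l=(A^lu|u)-\alpha(A^l1|1)=\sum_k\lambda_k^l\ell_k.
\]
It is a polynomial in the real and imaginary parts of the coefficients of $u$. Since $\operatorname{rk}A\le n$, it is nonzero exactly when $A$ has $n$ distinct positive eigenvalues, all with $\ell_k\ne0$.

Take $u=\eps(z^n+z^{n-1})$. On polynomials of degree less than $n$, the matrix of $A$ is invertible and tridiagonal, with nonzero entries next to the diagonal. So $1$ is a cyclic vector, and there are $n$ nonzero vectors $v_k'$, independent of $\eps$. As $u_k'=O(\eps)$, we get $\mathcal P(u)\ne0$ for small $\eps$. Hence $\mathcal P$ is nonzero on a dense set of polynomials of degree at most $n$, and $O_j$ is dense.

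Finally, let $O_j'$ be the open set of smooth data such that $\log\|u(t)\|_{H^{1/2+1/j}}>j\varphi(t)$ for some $t>j$. By Theorem~\ref{main} it contains all smooth resonant data, so it is dense. By Baire's theorem, $\bigcap_j(O_j\cap O_j')$ has the required properties.
\end{proof}

\section{Large time behavior for the case $\alpha\le0$}
This section proves Theorem~\ref{stretched}.

\subsection{The upper bound}
Apply Proposition~\ref{group} to the $\delta$-neighborhood of $[0,\|A\|]$ in $\C$. By \eqref{norm} and Lemma~\ref{Phi},
\[
X(t)^{1-\theta}\le(1+|t|)\exp\big(C\delta^{-\frac1{2s}}+\delta|t|\big),\qquad0<\delta\le1.
\]
The choice $\delta=(1+|t|)^{-\frac{2s}{2s+1}}$ gives \eqref{up}.

\subsection{Optimality of the exponent}
If $u$ solves the cubic Szeg\H{o} equation, then $zu(t,z^2)$ solves \eqref{eq} for every $\alpha$, as observed in \cite{X2}. So we may assume $\alpha=0$. We use the following form of the inverse spectral transform.

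\begin{theorem}[G\'erard and Grellier \cite{GG1,GG2,GG3}]\label{inv}
Let $a_j,b_j\in\C$ satisfy $|a_1|>|b_1|>\dots>|a_N|>|b_N|>0$. The matrix
\[
\mathcal C(z)=\Big(\frac{a_j-zb_k}{|a_j|^2-|b_k|^2}\Big)_{1\le j,k\le N}
\]
is invertible for $|z|\le1$. If $u(z)$ is the sum of the entries of $\mathcal C(z)^{-1}$, the positive singular values of $K_u$ are the $|b_k|$, and they are simple. The cubic Szeg\H{o} flow acts by $a_j\mapsto a_je^{it|a_j|^2}$ and $b_j\mapsto b_je^{it|b_j|^2}$. These functions $u$, for all $N\geq1$, form a dense subset of $H^s_+$.
\end{theorem}

The strategy of appending a cluster of small singular values, followed by Baire's theorem, comes from \cite[Chapter 6]{GG3}. Here the size of the cluster grows with time, so we need estimates which are uniform in this size.

\begin{lemma}\label{pos}
If all the $a_j,b_j$ are positive, then
\[
\|u\|_{H^s}\ge c_s\,b_N\prod_{j<k}\left(\frac{(a_j+a_k)(b_j+b_k)}{(a_j-b_k)(b_j-a_k)}\right)^{r/N},
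\]
and every factor of the product is at least $1$.
\end{lemma}
\begin{proof}
Write $\det\mathcal C(z)=\det\mathcal C(0)\prod_{i=1}^N(1-p_iz)$, with $|p_i|<1$. Cauchy's determinant formula, at $z=1$ and $z=0$, gives
\[
\prod_i|1-p_i|=\prod_j\frac{a_j-b_j}{a_j}\prod_{j<k}\frac{(a_j-b_k)(b_j-a_k)}{(a_j+a_k)(b_j+b_k)}.
\]
Each factor on the right lies in $(0,1)$.

The space $\{P/\det\mathcal C:\deg P<N\}$ contains $u$ and is $S^*$-invariant. So it contains the range of $K_u$, and equals it since $K_u$ has rank $N$. This range therefore contains the unit vectors $f_i=\sqrt{1-|p_i|^2}/(1-p_iz)$. By \eqref{norm} and the Cauchy--Schwarz inequality,
\[
\|u\|_{H^s}\ge c\,b_N\|f_i\|_{H^r}\ge c_s\,b_N|1-p_i|^{-r}.
\]
Take the geometric mean over $i$.
\end{proof}

Let $n$ be large and $\eps=1/\lceil C_0\log n\rceil$, where $C_0$ is a large absolute constant. Put
\[
p=\sqrt{1-\eps/n},\qquad\rho_j=\sqrt{n+j},\qquad\zeta_j=e^{2\pi ij/n},\qquad1\le j\le n.
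\]
Let $\mathcal C_n(z)$ be the matrix built from the pairs $(\rho_j,p\zeta_j\rho_j)$. Their moduli interlace, and the order in which pairs are listed does not affect $u$. All these numbers become positive at time $2\pi/\eps$, because $1/\eps$ is an integer and $p^2\rho_j^2=n+j-c_j$ with $c_j=\eps(1+j/n)$.

\begin{lemma}\label{cluster}
For $|z|\le p^{-1/2}$, the matrix $\mathcal C_n(z)$ is invertible and $\|\mathcal C_n(z)^{-1}\|_{\ell^\infty\to\ell^1}\le C\sqrt n$, with an absolute constant $C$.
\end{lemma}
\begin{proof}
The diagonal entries are $d_k=n(1-pz\zeta_k)/(\eps\rho_k)$. Choose $k_0$ minimizing $|1-pz\zeta_k|$. For all $k$,
\[
|1-pz\zeta_k|\ge1-\sqrt p\ge\frac\eps{4n},\qquad|1-pz\zeta_k|\ge\frac{\operatorname{dist}(k-k_0,n\mathbb Z)}n.
\]
Hence
\begin{equation}\label{dk}
|d_{k_0}|^{-1}\le C\sqrt n,\qquad\sum_{k\ne k_0}|d_k|^{-1}\le C\sqrt n\,\eps\log n.
\end{equation}
For $j\ne k$,
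\[
\left|\frac{(\mathcal C_n)_{jk}}{d_k}\right|=\left|\frac{c_k}{j-k+c_k}+\frac{\rho_j-\rho_k}{(j-k+c_k)d_k}\right|\le\frac{C\eps}{|j-k|}+\frac C{\sqrt n\,|d_k|}.
\]
Write $\mathcal C_n\operatorname{diag}(d_k^{-1})=I+N_0+N_1$, where $N_0$ consists of the off-diagonal entries of column $k_0$. Then $N_0^2=0$. As operators on $\ell^\infty$, $\|N_0\|\le C$ and $\|N_1\|\le C\eps\log n\le C/C_0$. If $C_0$ is large, $I+N_0+N_1$ therefore has a uniformly bounded inverse on $\ell^\infty$. We conclude by \eqref{dk}.
\end{proof}

\begin{proof}[Proof of \eqref{low}]
Fix a function $v$ as in Theorem~\ref{inv}, given by $N$ pairs, and a small $\beta>0$. Set
\[
\tau=\beta\Big(\frac\eps n\Big)^s,\qquad t_n=\frac{2\pi n}{\eps\tau^2}=\frac{2\pi}{\beta^2}\Big(\frac n\eps\Big)^{2s+1}.
\]
Change the squared moduli of the parameters of $v$ by at most $2\pi/t_n$, keeping their arguments, so that they all become positive at time $t_n$. The resulting functions $v_n$ tend to $v$ in $H^s$. For large $n$, their matrices have uniformly bounded inverses on a fixed disc of radius larger than $1$.

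Append the $n$ pairs $\tau n^{-1/2}(\rho_j,p\zeta_j\rho_j)$, whose moduli lie in $[\tau,\sqrt2\tau]$. Let $u_n$ be the solution with these initial parameters. In its initial matrix, the two off-diagonal blocks have uniformly bounded entries. By Lemma~\ref{cluster}, the new diagonal block has an inverse of norm $O(\tau)$ from $\ell^\infty$ to $\ell^1$. The Schur complement formula shows that $u_n(0)-v_n$ is holomorphic and bounded by $C_v\tau$ on $|z|\le p^{-1/2}$. Parseval's identity on the boundary circle gives
\[
\|u_n(0)-v_n\|_{H^s}\le C_v\tau\sup_l\,(1+l)^sp^{l/2}\le C_v'\tau(n/\eps)^s=C_v'\beta.
\]

At time $t_n$ all the parameters are positive. In Lemma~\ref{pos}, each of the $n(n-1)/2$ fractions with two new indices is at least $4/(\sqrt2-1)^2>e^2$. Hence
\[
\|u_n(t_n)\|_{H^s}\ge c_s\tau\exp\Big(r\,\frac{n(n-1)}{n+N}\Big).
\]
Since $t_n^{1/(2s+1)}\simeq n\log n$ for fixed $\beta$, we get, for large $n$,
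\[
\log\|u_n(t_n)\|_{H^s}\ge c_\beta\,t_n^{\frac1{2s+1}}/\log t_n.
\]
As $v$ and $\beta$ are arbitrary, the open set of data with $\log\|u(t)\|_{H^s}>j\varphi(t)$ for some $t>j$ is dense in $H^s_+$ for every $j$. Baire's theorem completes the proof.
\end{proof}

\section{Perspectives}
Two refinements are not settled here. For $\alpha\le0$, a factor $\log t$ separates our upper and lower bounds on $\log\|u(t)\|_{H^s}$. It comes from the harmonic sums in Lemma~\ref{cluster}. For $\alpha>0$ and $\frac12<s\le1$, we do not know whether the two-sided estimate in Theorem~\ref{main}(1) holds without the trace class assumption, although the rate \eqref{rate} does.

It would also be interesting to apply the factorization \eqref{factor} to the quadratic and truncated Szeg\H{o} equations of \cite{Th,BE}, which have the same Lax operator $K_u$.

\end{document}
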